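\documentclass{article}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Birationally rigid Fano manifolds are K\"ahler-Einstein}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\bC}{{\bf C}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bN}{{\bf N}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cV}{{\cal V}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\od}{\overline{d}}
\newcommand{\of}{\overline{f}}

This note is about K\"ahler-Einstein metrics on Fano varieties with few birational models. Throughout, $X$ is a complex projective variety of dimension $n\geq 2$ with an action of a reductive group $G$, which may be finite or trivial. We assume that
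\begin{itemize}
\item $X$ has terminal singularities;
\item the group of $G$-invariant classes of Weil divisors is generated by an ample Cartier divisor $H$;
\item $-K_{X}=rH$ with $r>0$.
\end{itemize}
We call $X$ a {\it factorial $G$-Fano variety}, of index $r$ and degree $H^{n}$. The main case is that of a Fano manifold whose invariant Picard group has rank one. One says that $X$ is {\it $G$-birationally rigid} if every $G$-Mori fibre space which is equivariantly birational to $X$ has a point as base and is isomorphic to $X$, equivariantly up to an automorphism of $G$. It is {\it superrigid} if, in addition, all these birational maps are isomorphisms.

\

Donaldson \cite{Do} showed that Tian's invariant $\alpha_{SO(3)}$ of the Mukai-Umemura $3$-fold is $5/6$. This exceeds $3/4$, so Tian's criterion \cite{T1} gives a K\"ahler-Einstein metric. That $3$-fold is $PSL(2,\bC)$-birationally rigid (see Section 3), and one can ask if rigidity alone forces the metric to exist. For trivial $G$ this is the conjecture of Kim, Okada and Won \cite[Conjecture 1.9]{KOW}, following Odaka and Okada \cite{OO}, that birationally rigid Fano varieties are K-stable. We prove

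\begin{thm}
A $G$-birationally rigid factorial $G$-Fano variety is K-polystable. If $G$ is trivial it is K-stable.
\end{thm}

The general results in the literature concern superrigid varieties and need further hypotheses. Odaka and Okada obtain slope stability, in index one, when $\vert -K_{X}\vert$ is free. Stibitz and Zhuang \cite{SZ}, whose work is the closest to ours, obtain K-stability when $\alpha(X)\geq 1/2$. Rigid varieties which are not superrigid, such as factorial nodal quartic $3$-folds \cite{Me}, present another difficulty: they do carry very singular mobile linear systems. Such varieties have been studied one family at a time, most recently in \cite{CO} and \cite{Ok}. Those two papers allow divisors which are not Cartier, and we make no claim about that part of the conjecture. In the equivariant setting, superrigidity gives no uniform lower bound on $\alpha_{G}$ \cite{CSZ}.

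\

By the solution of the Yau-Tian-Donaldson conjecture for Fano manifolds \cite{CDS}, \cite{T2}, Theorem 1 gives
\begin{cor}
Every birationally rigid Fano manifold has a K\"ahler-Einstein metric. So does every Fano manifold, of any Picard number, which is $G$-birationally rigid for some reductive group $G$.
\end{cor}

What we actually show is that instability produces a new birational model in a single step.
\begin{thm}
Suppose that $X$ is not K-polystable, or that $G$ is trivial and $X$ is neither K-stable nor $\bP^{n}$. Then there is a $G$-equivariant Sarkisov link from $X$ to a $G$-Mori fibre space $X'$ for which one of the following holds: the base has positive dimension; $X'$ is not a factorial $G$-Fano variety; the index of $X'$ exceeds $r$; the degree of $X'$ exceeds $H^{n}$.
\end{thm}

The main step is an adjunction inequality for average orders of vanishing (Proposition 1). It also bears on the ordinary $\alpha$-invariant. A K-semistable Fano variety has $\alpha\geq 1/(n+1)$ \cite{FO}. Jiang \cite{Ji} showed that among manifolds equality characterises $\bP^{n}$, and conjectured that all the others have $\alpha\geq 1/n$. In Section 2 we prove this for Picard number one.
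\begin{thm}
A K-semistable Fano manifold $X\neq\bP^{n}$ of Picard number one has $\alpha(X)\geq 1/n$.
\end{thm}
The quadric shows that the bound is sharp. The known results which we use are stated in Section 3, as (A)--(E).

\section{Proof of Theorems 1 and 2}

Theorem 1 follows from Theorem 2, since $\bP^{n}$ is not birationally rigid. As $\bP^{n}$ is K-polystable we assume from now on that $X\neq \bP^{n}$. Then $r\leq n$. (If $r>n$, vanishing theorems force $\chi(tH)=\binom{t+n}{n}$, so $H^{n}=1$ and $h^{0}(H)=n+1$, and $X=\bP^{n}$ by \cite{KO}.)

For a prime divisor $E$ over $X$ write $A(E)$ for the log discrepancy and
$$ S(E)=\lim_{N\rightarrow\infty}\frac{1}{N h^{0}(NH)}\sum_{i\geq 1}\dim\{s\in H^{0}(NH):\ord_{E}s\geq i\} $$
for the average order of vanishing. We call $E$ {\it destabilising} if it is $G$-invariant, $A(E)\leq rS(E)$, and there is an effective $\Gamma\sim_{\bQ}-K_{X}$ with $(X,\Gamma)$ log canonical and $\ord_{E}\Gamma=A(E)$. By (A), the hypothesis of Theorem 2 provides a destabilising divisor.

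We will bound $S(E)$ by restricting sections to a second divisor $F$. This idea comes from Abban and Zhuang \cite{AZ}. In their method one goes on to study $F$ near the centre of $E$, about which we know nothing here. We work instead at a general point of $F$ and use a Wronskian, as in the classical Pl\"ucker formulae.

\

We start with two lemmas about a projective manifold $Z$ of dimension $n-1$ with a reduced simple normal crossing divisor $B$. Put $\cT=T_{Z}(-\log B)$. Slopes are taken with respect to movable curve classes, as in (D).

\begin{lem}
Let $P,P'$ be semiample $\bQ$-divisors on $Z$, with $P$ big. Let $\gamma_{0}$ be a movable class with $P'\cdot\gamma_{0}=0$ and $(K_{Z}+B)\cdot\gamma_{0}<0$. Then there is a movable class $\gamma$ with
$$P'\cdot\gamma=0,\qquad P\cdot\gamma=P\cdot\gamma_{0},\qquad (K_{Z}+B)\cdot\gamma\leq (K_{Z}+B)\cdot\gamma_{0},$$
for which all the Harder-Narasimhan slopes of $\cT$ are non-negative.
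\end{lem}

Since $P$ is big, the movable classes satisfying the two equations form a compact set. Let $\gamma$ minimise $K_{Z}+B$ on this set and define $\kappa>0$ by $(K_{Z}+B+\kappa P)\cdot\gamma=0$. Take a rational $\kappa'>\kappa$. Then $K_{Z}+B+\kappa'P$ is positive on all non-zero movable classes killed by $P'$. By compactness, $K_{Z}+B+\kappa'P+lP'$ is positive on all non-zero movable classes for large $l$, and so is pseudo-effective. Represent $\kappa'P+lP'$ by a small multiple of a general smooth divisor. By (D), every subsheaf of $\cT^{*}$ has degree at most
$$(K_{Z}+B+\kappa'P+lP')\cdot\gamma=(\kappa'-\kappa)P\cdot\gamma.$$
Letting $\kappa'$ tend to $\kappa$ proves the lemma.

\

Fix a movable class $\gamma$ for which the slopes are non-negative. Let $0=\cT_{0}\subset\dots\subset\cT_{h}=\cT$ be the Harder-Narasimhan filtration. Write $k_{b}$ for the rank of $\cT_{b}$ and $\mu_{b}$ for the slope of $Q_{b}=\cT_{b}/\cT_{b-1}$, and set $\mu_{h+1}=0$. For $0<b<h$ we have $\mu_{b}>0$ and $2\mu_{b}>\mu_{b+1}$. So the map $\Lambda^{2}\cT_{b}\rightarrow\cT/\cT_{b}$ given by the Lie bracket vanishes. The saturation of $\cT_{b}$ in $T_{Z}$ is then a foliation of positive minimal slope, and by (D) its leaves are algebraic.

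Choosing transcendence bases of the nested fields of first integrals, we get rational functions $z_{1},\dots,z_{n-1}$ such that each $\cT_{b}$ is generically spanned by the $\partial/\partial z_{i}$ with $i\leq k_{b}$. The {\it type} of a multi-index $I\in\bN^{n-1}$ is $v=(v_{h},\dots,v_{1})$, where $v_{b}$ is the sum of the $I_{i}$ with $k_{b-1}<i\leq k_{b}$. We order types lexicographically, comparing $v_{h}$ first. We order multi-indices by type, breaking ties lexicographically.

Take a very general point $o\in Z$. For a non-zero function $g$ regular at $o$, let $\nu(g)$ be the least exponent in its Taylor series in the $z_{i}-z_{i}(o)$. This extends to a valuation of $\bC(Z)$ with value group $\bZ^{n-1}$. On a finite-dimensional space $V$ of functions the set of values $\nu(V)$ has exactly $\dim V$ elements. Put $\ell_{b}(I)=I_{1}+\dots+I_{k_{b}}$.

\begin{lem}
Let $g_{1},\dots,g_{M}$ be a basis of $V\subset\bC(Z)$. Let $L_{i}$ be $\bQ$-divisors with $\Div g_{i}+L_{i}\geq 0$ and with each $L_{i}-L_{1}$ supported on $B$. Then, for very general $o$,
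$$\sum_{i}L_{i}\cdot\gamma\ \geq\ \sum_{I\in\nu(V)}\ \sum_{b=1}^{h}(\mu_{b}-\mu_{b+1})\,\ell_{b}(I).$$
\end{lem}

Rounding down, we may suppose that the $L_{i}$ are integral. Regard $\cV=\bigoplus\cO(-L_{i})$ as a sheaf of $M$-tuples $(c_{i})$ of rational functions. For a type $v$, let $\cV^{\geq v}$ be the saturated subsheaf defined by
$$\sum_{i}c_{i}\,\partial^{I}g_{i}=0\qquad\mbox{for all $I$ of type less than $v$},$$
and define $\cV^{>v}$ similarly. Each matrix of derivatives $(\partial^{I}g_{i})$ occurring here has its generic rank at $o$. So the rank $M_{v}$ of $\cV^{\geq v}/\cV^{>v}$ is the number of elements of $\nu(V)$ of type $v$. These ranks add up to $M$, so the non-zero quotients are those of a finite filtration of $\cV$.

Let $\Xi$ be a composition of local vector fields, of which $v_{b}$ are taken from $\cT_{b}$ for each $b$. For $(c_{i})$ in $\cV^{\geq v}$ consider the function
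$$\sigma=\sum_{i}c_{i}\,\Xi(g_{i}).$$
By the Leibniz rule $\Xi$ is a combination of operators $\partial^{I}$ of type at most $v$. Its part of type exactly $v$ is the product of the images of the vector fields in the $Q_{b}$. So $\sigma$ is linear over functions in each vector field, depends only on these images, and vanishes for all $\Xi$ exactly when $(c_{i})$ lies in $\cV^{>v}$.

We claim that $\sigma$ is regular. Let $\psi$ be a local equation for $L_{1}$. The operator $\psi^{-1}\Xi\psi-\Xi$ involves only types less than $v$, so $\sigma=\sum(c_{i}/\psi)\,\Xi(\psi g_{i})$. Now $\psi g_{i}$ is a section of $\cO(L_{i}-L_{1})$. This sheaf is preserved by logarithmic vector fields, because $L_{i}-L_{1}$ is supported on $B$. Since $c_{i}/\psi$ is a section of $\cO(L_{1}-L_{i})$, the claim follows.

Thus $\cV^{\geq v}/\cV^{>v}$ injects into $(\bigotimes_{b}Q_{b}^{\otimes v_{b}})^{*}$, which is semistable of slope $-\sum v_{b}\mu_{b}$. Adding degrees gives $-\sum L_{i}\cdot\gamma\leq-\sum_{v}M_{v}\sum_{b}v_{b}\mu_{b}$. Summation by parts turns this into the stated inequality.

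\

Next we describe the divisors $F=F_{1}+\dots+F_{c}$ that we will use. In each case the components form a single $G$-orbit.
\begin{itemize}
\item {\it Case I.} $F$ is a divisor on $X$. We put $X'=Y=X$, $F'=F$ and $a=0$, and let $\pi$ be the identity.
\item {\it Case II.} There is a link
$$X\stackrel{\pi}{\longleftarrow}Y\dashrightarrow Y'\longrightarrow X'$$
as in (C), where $\pi$ has exceptional divisor $F$ with discrepancy $a>0$ and the last map contracts $F'$. Moreover $X'$ is a factorial $G$-Fano variety, with generator $H'$, index $r'\leq r$ and degree $H'^{n}\leq H^{n}$.
\end{itemize}
In both cases $F\sim mH'$ on $X'$ and $F'\sim m'H$ on $X$, for positive integers $m,m'$. The transform of $\pi^{*}H$ on $X'$ is an invariant integral class $pH'$. Transforming $\pi^{*}F'$ and $-K_{Y}=r\pi^{*}H-aF$ to $X'$, we find
\begin{equation}\label{eq:p}
p=\frac{m}{m'}\ord_{F_{i}}F'\in\bZ,\qquad a=\frac{rp-r'}{m}.
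\end{equation}

The varieties $X\setminus F'$ and $X'\setminus F$ have the same prime divisors, so they have the same ring of regular functions $R$. For $g\in R\setminus 0$ set $d(g)=-m\min_{i}\ord_{F_{i}}g\geq 0$. Let $N$ run over multiples of $mm'$. Then $H^{0}(X',NH')$ is the subspace $\{d\leq N\}$ of $R$. Also $H^{0}(X,NH)$ is the subspace $R_{N}$ of functions with $\Div g+(N/m')F'\geq 0$ on $X$. By (\ref{eq:p}), the section corresponding to $g\in R_{N}$ has order $\ord_{F_{i}}g+pN/m$ along $F_{i}$.

Choose a rational function $w$ with $\ord_{F_{1}}w=1$. For $j\geq 0$ define finite-dimensional subspaces of $\bC(F_{1})$ by
$$V_{N,j}=\{(w^{j}g)\vert_{F_{1}}:g\in R_{N},\ d(g)\leq mj\},\qquad V'_{j}=\{(w^{j}g)\vert_{F_{1}}:g\in R,\ d(g)\leq mj\}.$$
The other components give spaces $V_{N,j}^{(i)}$, which are isomorphic to $V_{N,j}$ by the $G$-action. Taking leading terms embeds each graded piece of $R_{N}$, filtered by $d$, in their sum:
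\begin{equation}\label{eq:gr}
{\rm gr}_{j}R_{N}\hookrightarrow\bigoplus_{i=1}^{c}V_{N,j}^{(i)}.
\end{equation}
The class $\pi^{*}H-\epsilon F$ is ample on $Y$ for small $\epsilon>0$. So for suitable $N_{0},j_{0}$ and each $i$, there is an element of $R_{N_{0}}$ with order $-j_{0}$ along $F_{i}$ and larger order along the other components. Multiplying by these elements shows that $\dim{\rm gr}_{j}R_{N}\geq c\dim V_{N-N_{0},j-j_{0}}$. Together with (\ref{eq:gr}), and the same argument on $X'$, this gives
\begin{equation}\label{eq:dim}
\sum_{j}\dim V_{N,j}\sim\frac{H^{n}}{c\,n!}N^{n},\qquad \sum_{mj\leq N}\dim V'_{j}\sim\frac{H'^{n}}{c\,n!}N^{n}.
\end{equation}

Now let $Z$ be a smooth model of $F_{1}$ and let $\nu$ be a valuation of the kind constructed above. We choose $o$ so that all elements of all the $V'_{j}$ are regular there. The points $(N,mj,I)$ with $I\in\nu(V_{N,j})$ form a semigroup, and so do those with $I\in\nu(V'_{j})$ and $mj\leq N$. By the ampleness just used, the spaces in question define birational maps of $F_{1}$ for all large $(N,j)$ in an open cone. So both semigroups generate the lattice $mm'\bZ\times m\bZ\times\bZ^{n-1}$.

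By (E) the two semigroups define convex bodies $\Delta$ and $\Delta'$ in $\bR_{\geq 0}^{n}$. We write $d$ for the first co-ordinate on this space. If $\cC$ is the closed convex cone spanned by the $(mj,I)$ with $I\in\nu(V'_{j})$, then
\begin{equation}\label{eq:bodies}
\Delta'=\cC\cap\{d\leq 1\},\qquad \Delta\subset\cC,\qquad \Vol\Delta'\leq\Vol\Delta,
\end{equation}
the last by (\ref{eq:dim}). In Case I, $\Delta=\Delta'$. The body $\Delta$ contains the origin, from the constant function. It also contains a point with $d=p$, from a section of order zero along every $F_{i}$.

A bar will denote the mean value over $\Delta$. The number $\od$ depends only on the dimensions of the $V_{N,j}$, and not on $\nu$. Set
$$\of=\frac{p-\od}{m},\qquad\theta=\of-\frac{a}{r}=\frac{1}{m}\Big(\frac{r'}{r}-\od\Big).$$
If $F$ is irreducible then $\of=S(F)$. By (\ref{eq:bodies}) the proportion of $\Delta$ on which $d\leq x$ is at most $x^{n}$. Hence
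\begin{equation}\label{eq:theta}
\od\geq\frac{n}{n+1},\qquad m\theta\leq 1-\od\leq\frac{1}{n+1},
\end{equation}
with equalities in Case I. In particular $r\theta<1$.

Fix $b$ and write $k=k_{b}$ and $\ell=\ell_{b}$. The next lemma rests on the fact that $H'$ is Cartier.

\begin{lem}
For all $\lambda\geq 0$,
$$\int_{\cC}e^{-d-\lambda\ell}\leq(1+\lambda)^{-k}\int_{\cC}e^{-d}.$$
\end{lem}

Write points of $\cC$ as $(d,x,y)$ with $x\in\bR_{\geq 0}^{k}$, so that $\ell=\sum x_{i}$. Let $\cC(d,y)\subset\bR_{\geq0}^{k}$ denote a slice. Let $\Lambda\subset X'$ be the closure of the leaf of $\cT_{b}$ through $o$, a variety of dimension $k$. Exponents with $y=0$ precede all others in our ordering. So the number of elements of $\nu(V'_{j})$ with $y=0$ is the dimension of the restriction of $V'_{j}$ to $\Lambda$. For large $j$ this is $h^{0}(\Lambda,mjH')$. Since $H'^{k}\cdot\Lambda\geq 1$, counting lattice points gives $\Vol\cC(1,0)\geq 1/k!$.

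It suffices to prove the inequality for each fixed $y$. Put $\rho(d)=(k!\Vol\cC(d,y))^{1/k}$, which we may suppose is not identically zero. We have $\cC(d+\epsilon,y)\supset\cC(d,y)+\epsilon\,\cC(1,0)$. So the Brunn-Minkowski inequality gives $\rho(d+\epsilon)\geq\rho(d)+\epsilon$ whenever $\rho(d)>0$. Hence the function $\tau(u)=\inf\{d:\rho(d)\geq u\}$ satisfies $\tau(u+\epsilon)\leq\tau(u)+\epsilon$ for $u,\epsilon>0$.

Among subsets of $\bR_{\geq 0}^{k}$ of volume $\rho^{k}/k!$, the integral of $e^{-\lambda\ell}$ is largest for the simplex $\{\ell\leq\rho\}$. Using this and exchanging the order of integration,
$$\int_{0}^{\infty}e^{-t}\int_{\cC(t,y)}e^{-\lambda\ell}\,dx\,dt\ \leq\ \int_{0}^{\infty}e^{-\tau(u)-\lambda u}\frac{u^{k-1}}{(k-1)!}\,du,$$
with equality when $\lambda=0$. Finally $\tau(u)+\lambda u\geq\tau((1+\lambda)u)$, and the substitution $u'=(1+\lambda)u$ completes the proof.

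\begin{lem}
If $\theta>0$ then $\overline{\ell}\geq km\theta$.
\end{lem}

In Case I, differentiate Lemma 3 at $\lambda=0$ to get $\int_{\cC}\ell e^{-d}\geq k\int_{\cC}e^{-d}$. By homogeneity this says that $(n+1)!\int_{\Delta}\ell\geq k\,n!\Vol\Delta$, which is the assertion.

In Case II we have less information about $\Delta$, and we must use the integrality of $p$. Since $\theta>0$ we have $r'/r>n/(n+1)$. As $r'\leq r\leq n$, this forces $r'=r$. Then (\ref{eq:p}) and $a>0$ give $p\geq 2$.

Let $\chi$ be the probability density of the linear function $d+\ell/k$ on $\Delta$. Its support is an interval containing $[0,2]$, and $\chi^{1/(n-1)}$ is concave there by Brunn-Minkowski. Take $\lambda=1/k$ in Lemma 3. Since $(1+1/k)^{k}\geq 2$, homogeneity and (\ref{eq:bodies}) give
$$\Vol\big(\cC\cap\{d+\ell/k\leq 1\}\big)\leq\tfrac{1}{2}\Vol\Delta.$$
Each level set in $\Delta$ lies in the corresponding level set in $\cC$, so $\chi(x)\leq\frac{n}{2}x^{n-1}$.

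We now make a comparison of the kind used in \cite{Fu2} and \cite{SZ}. Let $\chi_{0}(x)=\frac{n}{2}\min(x,2-x)^{n-1}$ on $[0,2]$, extended by zero. This is a probability density with mean $1$, and $\chi\leq\chi_{0}$ on $[0,1]$. On $[1,2]$ the function $\chi^{1/(n-1)}-\chi_{0}^{1/(n-1)}$ is concave, and it is non-negative at $2$. So there is an $x_{0}$ with $\chi\leq\chi_{0}$ to its left and $\chi\geq\chi_{0}$ to its right. Then $\int(x-x_{0})(\chi-\chi_{0})\geq 0$, so $\od+\overline{\ell}/k\geq 1$. By (\ref{eq:theta}) this proves the lemma.

\

We can now state the adjunction inequality. Let $F$ be as in Case I or Case II. Let $E$ be a $G$-invariant prime divisor, exceptional over $X$, which is not a component of $F$. Let $W$ be a $\bQ$-factorial klt projective variety, birational to $X$, whose prime divisors are exactly those of $X$ together with $E$ and the $F_{i}$. We do not need $G$ to act on $W$. We keep the name $H$ for the class on $W$ such that $\sum_{D\subset W}\ord_{D}(s)D\sim NH$ for sections $s$ of $NH$ on $X$. Thus
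\begin{equation}\label{eq:K}
-(K_{W}+E)=rH-aF-A(E)E.
\end{equation}

\begin{prop}
Suppose that $W\rightarrow W'$ is the contraction of an extremal ray, with exceptional locus $F_{1}$, and let $C$ be a contracted curve. Put $L=H-\of F-S(E)E$. Then $L\cdot C\geq 0$, and if $\theta>0$ then
$$L\cdot C\ \geq\ -m\theta\,(K_{W}+E+F)\cdot C.$$
\end{prop}

The contracted curves are numerically proportional and cover $F_{1}$. So any effective divisor not containing $F_{1}$, for example $E$, is non-negative on $C$.

The order of vanishing of sections along $E$ filters $R_{N}$, and induces a filtration on the subquotient $V_{N,j}$. Choose a basis $g_{i}$ of $V_{N,j}$ adapted to this filtration, with weights $e_{i}$. Lift each $g_{i}$ to a section $s_{i}$ with $\ord_{E}s_{i}=e_{i}$. Then
$$D_{i}=\Div_{W}s_{i}-(pN/m-j)F-e_{i}E$$
is effective and does not contain $F_{1}$. The map (\ref{eq:gr}) respects the filtrations, and its $c$ summands are isomorphic as filtered spaces because $E$ is invariant. So $c$ times the sum of all the $e_{i}$, over all $j$, is at least the sum in the definition of $S(E)$. By (\ref{eq:dim}), the average of $e_{i}/N$ has lower limit at least $S(E)$. The average of $p/m-j/N$ tends to $\of$. Hence
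\begin{equation}\label{eq:av}
L\cdot C\ \geq\ \limsup_{N\rightarrow\infty}\ \big(\mbox{average over $i,j$ of }D_{i}\cdot C/N\big)\ \geq\ 0.
\end{equation}

For the second assertion we may now suppose that $(K_{W}+E+F)\cdot C<0$. Take a resolution $Z$ of $F_{1}$, with induced map $\phi:Z\rightarrow W$, such that the support $B$ of $\phi^{*}E$ has simple normal crossings.

On the normalisation of $F_{1}$, the restriction of $K_{W}+E+F$ is the canonical class plus an effective divisor, the different. The different has coefficient at least $1$ along every divisor lying over $E$. To see this, cut $W$ by a transverse surface, which has a quotient singularity, and pass to its smooth local cover. There the coefficient is at least the intersection number of the given branch with the preimage of $E$, so is at least $1$. By the Hurwitz formula, passing to the cover multiplies one minus the coefficient by the ramification index, so preserves its sign.

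Take a general complete intersection curve in a general fibre of the normalisation of $F_{1}$ over its image in $W'$. It avoids any given set of codimension two. So it lifts to a curve on $Z$ whose class $\gamma_{0}$ is movable, and, rescaling $C$ to be $\phi_{*}\gamma_{0}$,
$$(K_{Z}+B)\cdot\gamma_{0}\leq(K_{W}+E+F)\cdot C<0.$$
Apply Lemma 1, with $P$ and $P'$ pulled back from ample divisors on $W$ and $W'$. The resulting class $\gamma$ pushes forward into the extremal ray and has the same degree as $C$. So $\phi_{*}\gamma=C$.

Use $\gamma$ to define $\nu$. For fixed $N,j$ put $L_{i}=\phi^{*}D_{i}-\Div g_{i}$. Then $L_{i}-L_{1}=(e_{1}-e_{i})\phi^{*}E$ is supported on $B$, and $L_{i}\cdot\gamma=D_{i}\cdot C$. There are only countably many $V_{N,j}$, so one point $o$ serves in Lemma 2 for all of them. Sum over $j$ and let $N\rightarrow\infty$. By (\ref{eq:av}), (E) and Lemma 4,
$$L\cdot C\geq\sum_{b}(\mu_{b}-\mu_{b+1})\overline{\ell_{b}}\geq m\theta\sum_{b}(\mu_{b}-\mu_{b+1})k_{b}=-m\theta\,(K_{Z}+B)\cdot\gamma.$$
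Since $(K_{Z}+B)\cdot\gamma\leq(K_{W}+E+F)\cdot C$, this proves the Proposition.

\begin{lem}
In the situation of Proposition 1, suppose that $A(E)\leq rS(E)$. In Case II suppose also that $F\cdot C<0$. Then $(K_{W}+E)\cdot C\leq 0$.
\end{lem}

Put $x=(K_{W}+E)\cdot C$ and $y=-F\cdot C$, and suppose that $x>0$. By (\ref{eq:K}),
$$L=-\frac{1}{r}(K_{W}+E)-\theta F-\Big(S(E)-\frac{A(E)}{r}\Big)E,$$
so $0\leq L\cdot C\leq\theta y-x/r$. Thus $\theta y>0$. We know that $\theta>0$ in Case I and $y>0$ in Case II, so both are positive. Since $r\theta<1$ we get $y>x$. The Proposition now gives $\theta y-x/r\geq m\theta(y-x)\geq\theta(y-x)$. So $r\theta\geq 1$, which is a contradiction.

\

We turn to the proof of Theorem 2. Let $E$ be a destabilising divisor. It is exceptional over $X$, since an invariant prime divisor in the class $mH$ has $rS=r/(m(n+1))<1=A$. Put $t=A(E)-\frac{1}{2}$. Let $\Gamma_{0}\sim_{\bQ}-K_{X}$ be a small multiple of a general very ample divisor, and set
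$$\Gamma_{t}=\frac{t}{A(E)}\Gamma+\Big(1-\frac{t}{A(E)}\Big)\Gamma_{0}.$$
The pair $(X,\Gamma_{t})$ is klt and $\ord_{E}\Gamma_{t}=t$. For sufficiently divisible $q$, let $\cM_{q}$ be the system of divisors in $\vert-qK_{X}\vert$ with order at least $qt$ along $E$. It is $G$-invariant and contains $q\Gamma_{t}$.

We first use Case I to show that $\cM_{q}$ is mobile. The log discrepancy of $E$ for $(X,\Gamma_{t})$ is $\frac{1}{2}$, so (B) gives a model $W_{0}\rightarrow X$ extracting only $E$. Run the minimal model program for the effective class
$$J_{0}=rH-tE=-(K_{W_{0}}+E)+\tfrac{1}{2}E.$$
Suppose that some step is divisorial, and let $W\rightarrow W'$ be the first. It contracts a divisor $F_{1}$ in the stable base locus of $J_{0}$. The divisor $\Gamma_{t}$ shows that $F_{1}\neq E$. So $F_{1}$ is a fixed component of $\cM_{q}$, its orbit is finite, and we are in Case I. For a contracted curve, $J_{0}\cdot C<0$ implies $(K_{W}+E)\cdot C>0$, contrary to Lemma 5.

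So the program consists of flips, and $J_{0}$ becomes semiample. Fix $q\geq 2$, sufficiently divisible, such that $qJ_{0}$ becomes free, and put $\cM=\cM_{q}$. Then $\cM$ is mobile, $\ord_{E}\cM=qt$, and
\begin{equation}\label{eq:mult}
\ord_{D}\cM_{jq}=j\ord_{D}\cM
\end{equation}
for all $j\geq 1$ and all prime divisors $D$ over $X$.

Since $t>A(E)-1$, the pair $(X,\frac{1}{q}\cM)$ is not canonical. So (C) gives a link, starting with the extraction of a divisor $F$, for which
$$\sigma=\frac{1}{q}\ord_{F_{i}}\cM-a>0.$$
Suppose that this link has none of the four properties listed in Theorem 2. Then we are in Case II. If $E$ were a component of $F$ we would have $F=E$, by invariance, and then $rS(E)=a+r\theta<a+1=A(E)$. So $E$ is not a component of $F$.

As $q\Gamma_{t}\in\cM$, each $F_{i}$ has log discrepancy at most $1-\sigma$ for $(X,\Gamma_{t})$. By (B) there is a model $W_{1}\rightarrow X$ extracting exactly $E$ and the $F_{i}$. On it we run the program for
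$$J_{1}=rH-aF-tE=-(K_{W_{1}}+E)+\tfrac{1}{2}E.$$
By (\ref{eq:mult}), the system $\vert jqJ_{1}\vert$ has fixed part exactly $jq\sigma F$ for every $j$. So the program must have a divisorial step, and the first such step $W\rightarrow W'$ contracts a component of $F$. Let $C$ be a contracted curve, so that $J_{1}\cdot C<0$. The mobile class $J_{1}-\sigma F$ is non-negative on $C$, and hence $F\cdot C<0$. Also $(K_{W}+E)\cdot C>0$. This contradicts Lemma 5, and Theorem 2 is proved.

\section{The smallest $\alpha$-invariants}

Here we prove Theorem 3. We take $G$ trivial and use the algebraic description of $\alpha(X)$, as the infimum of the log canonical thresholds of effective divisors $\bQ$-linearly equivalent to $-K_{X}$. As before, $r\leq n$.

Suppose that $\alpha(X)<1/n$. By convexity there is a prime divisor $F\sim mH$ such that $\frac{r}{m}F$ has log canonical threshold less than $1/n$. Let $E$ be a divisor computing this threshold. Write $A=A(E)$, $S=S(E)$ and $T=\frac{1}{m}\ord_{E}F$, so that
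\begin{equation}\label{eq:T}
T>nA/r.
\end{equation}
If $E=F$ this says $r>nm$, so $E$ is exceptional. K-semistability gives $S\leq A/r$.

We claim that, for any effective $D\sim_{\bQ}H$ not containing $F$,
\begin{equation}\label{eq:lower}
(n+1)S\geq T+\ord_{E}D.
\end{equation}
Filter $H^{0}(NH)$ by the order along $F$. The $j$th graded piece is the restriction of $H^{0}((N-jm)H)$ to $F$, and $E$ induces on it the quotient filtration, shifted by $jmT$. The average of $jm/N$ tends to $1/(n+1)$. So $(n+1)S=T+nS_{F}$, where $S_{F}$ is the limiting mean slope of the quotient filtration on the section ring of $F$. By \cite{BC}, $S_{F}$ is the mean of a non-negative concave function on a convex body of dimension $n-1$. The supremum of this function is the maximal slope, which is at least $\ord_{E}D$. The mean of such a function is at least $1/n$ times its supremum, and (\ref{eq:lower}) follows.

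In particular every such $D$ has $\ord_{E}D<A/r$. Adding a general divisor to the log canonical multiple of $F$ gives a divisor $\Gamma$ as in Section 1, so we again have the model $W_{0}$ extracting $E$. On it the class $H-(A/r)E$ has $F$ in its stable base locus. There is no other divisor in this locus, since the class is a positive combination of $H$ and $F=m(H-TE)$. So the program for this class reaches, after flips, a contraction $W\rightarrow W'$ of $F$, and $W'$ has Picard number one.

For a contracted curve we have $H\cdot C\geq 0$ and $F\cdot C<0$, so $E\cdot C>0$. Normalise $E\cdot C=1$ and put $\eta=H\cdot C$, so that $0\leq\eta<A/r$. The big class $H-\eta E$ is pulled back from an ample class on $W'$. A general member gives a divisor $D$ as above with $\ord_{E}D=\eta$, and therefore $(n+1)S\geq T+\eta$.

Now apply Proposition 1, in Case I, where $m\of=m\theta=1/(n+1)$. After multiplying by $n+1$ it reads
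$$(n+1)\eta+(T-\eta)-(n+1)S\ \geq\ r\eta-A+m(T-\eta).$$
The left hand side is at most $(n-1)\eta$. As $m\geq 1$ we get
$$T\leq A+(n-r)\eta\leq nA/r,$$
contrary to (\ref{eq:T}). This proves Theorem 3.

\section{Review of the background}

\noindent{\bf (A) The valuative criterion.} A K-semistable $X$ has $A(E)\geq rS(E)$ for all $E$. A non-trivial special test configuration is induced by a prime divisor $E$ over $X$, and its Futaki invariant is a positive multiple of $A(E)-rS(E)$ \cite{Fu1}, \cite{Li}. Such a divisor is a log canonical place of a log canonical pair $(X,\Gamma)$ with $\Gamma\sim_{\bQ}-K_{X}$ \cite{BLX}. If $X$ is not K-stable, there is a non-trivial special test configuration with non-positive Futaki invariant \cite{LX}. If $X$ is not K-polystable and $G$ is reductive, it can be taken $G$-equivariant \cite{Zh}, and then $E$ is $G$-invariant.

\

\noindent{\bf (B) Extractions} \cite[Corollaries 1.3.2, 1.4.3]{BCHM}. Let $(X,\Gamma)$ be klt, where $\Gamma\sim_{\bQ}-K_{X}$ contains a positive multiple of a general ample divisor. Given finitely many exceptional divisors of log discrepancy at most $1$, there is a $\bQ$-factorial projective model $W\rightarrow X$ whose exceptional divisors are exactly these. It is of Fano type. So the minimal model program can be run for any effective class $J$, through $\bQ$-factorial klt varieties, and ends with $J$ semiample. The divisors contracted are exactly those in the stable base locus of $J$.

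\

\noindent{\bf (C) Sarkisov links.} A $G$-Mori fibre space is a terminal projective $G$-variety, on which invariant Weil divisor classes are $\bQ$-Cartier, with an equivariant contraction to a base of smaller dimension. The anticanonical class must be relatively ample and the relative invariant Picard number must be one.

Let $\cM\subset\vert-qK_{X}\vert$ be an invariant mobile system with $(X,\frac{1}{q}\cM)$ not canonical. Then there is an equivariant map $\pi:Y\rightarrow X$ whose exceptional divisors $F_{i}$ form one orbit, with $-F$ relatively ample, $K_{Y}=\pi^{*}K_{X}+aF$ and $\ord_{F_{i}}\cM>qa>0$. There is also an isomorphism in codimension one $Y\dashrightarrow Y'$ with one of two outcomes. Either $X'=Y'$ is a $G$-Mori fibre space with a base of positive dimension, or $Y'$ contracts an orbit of divisors $F'\neq F$ to give a $G$-Mori fibre space $X'$ over a point.

This is the first step of the Sarkisov program \cite{Co}, and we recall the construction. It is valid in all dimensions by \cite{BCHM}. The programs are run equivariantly \cite{Pr}; the identity component of $G$ acts trivially on divisor classes, so only a finite group affects the choice of steps.

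Let $\lambda<1/q$ be the canonical threshold of $\cM$. Resolve $\cM$ equivariantly and run the $(K+\lambda\cM)$-program over $X$. This gives a terminal model which extracts just the crepant divisors of $(X,\lambda\cM)$. From there the $K$-program over $X$ ends at $X$, and we take its last step as $\pi$. So $Y$ is terminal and $\lambda\ord_{F_{i}}\cM=a$.

The class $-(K_{Y}+\lambda\cM)$ is nef and big. Run the $(K_{Y}+\lambda\cM)$-program until the first step which is not a flip. Discrepancies of the canonical pair increase strictly over the modified loci, so the varieties stay terminal. Since the invariant Picard number of $Y$ is two, we reach one of the stated outcomes. If $F'$ were equal to $F$, the Fano varieties $X$ and $X'$ would be isomorphic in codimension one, hence isomorphic. This is impossible, because the discrepancy of $F_{i}$ for the pair has become positive.

\

\noindent{\bf (D) Slopes.} On a projective manifold $Z$ the cone of movable curve classes is dual to the cone of pseudo-effective divisors \cite{BDPP}. For any movable class $\gamma$, Harder-Narasimhan filtrations exist and reflexive tensor products of semistable sheaves are semistable \cite{GKP}.

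We use two theorems of Campana and P\u{a}un \cite[Theorems 1.1, 1.3]{CP}. The first says that a foliation of positive minimal slope has algebraic leaves. For the second, let $B+B'$ have simple normal crossing support and coefficients in $[0,1]$, with $B$ reduced, $B'\geq 0$ and $K_{Z}+B+B'$ pseudo-effective. Then every quotient of the orbifold cotangent bundle of $(Z,B+B')$, on an adapted cover, has non-negative degree on the pull-back of $\gamma$. That bundle contains the pull-back of $\Omega^{1}_{Z}(\log B)$, and its determinant is the pull-back of $K_{Z}+B+B'$. So every subsheaf of $\Omega^{1}_{Z}(\log B)$ has degree at most $(K_{Z}+B+B')\cdot\gamma$.

\

\noindent{\bf (E) Okounkov bodies} \cite{KK}, \cite{Bo}. Let $\Sigma\subset\bN\times\bZ^{n}$ be a semigroup generating a lattice $N_{0}\bZ\times\Lambda$ of rank $n+1$, whose level sets $\Sigma_{N}$ have $O(N^{n})$ elements. Then the closure of $\bigcup_{N>0}\Sigma_{N}/N$ is a compact convex body. The counting measures on $\Sigma_{N}/N$, divided by $N^{n}$, converge to Lebesgue measure on this body, normalised by $\Lambda$.

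\

To finish, we check that the Mukai-Umemura $3$-fold falls under Theorem 1, with $G=PSL(2,\bC)$. As described in \cite{Do}, the proper invariant subvarieties are a rational normal curve and the surface swept out by its tangent lines. An invariant mobile system $\cM\subset\vert-qK_{X}\vert$ can therefore only have base points on the curve, and it has the same multiplicity $\mu$ at each of them. Intersecting with a tangent line gives $q\geq 2\mu$. So $(X,\frac{1}{q}\cM)$ is canonical, and $X$ is $G$-birationally rigid by the Noether-Fano inequality \cite{Co}. Thus Corollary 1 recovers the K\"ahler-Einstein metric of \cite{Do} without identifying the singularity of the invariant surface.

\end{document}
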